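\documentclass[11pt]{amsart}
\usepackage{hyperref}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}

\title[Pathwise Uniqueness for Stable SDEs]{Self-Similar Processes Started from the Origin and Pathwise Uniqueness for Stable SDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Two solutions of $dX=\sigma(X_-)\,dZ$ with the same noise separate only if their difference can be started from the origin. For stable noise this difference resembles a self-similar Markov process.

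We use this to find the least H\"older exponent of $\sigma$ that guarantees pathwise uniqueness, for every non-degenerate strictly stable process. On the line it is $\min\{1,\frac1\alpha+|2\rho-1|\}$, where $\alpha$ is the index and $\rho$ the positivity parameter. In higher dimensions it is $1$, also for Brownian motion. Below this exponent there are uniformly elliptic equations without a strong solution.

For piecewise Lipschitz coefficients and $\alpha\in(1,2)$ we give a necessary and sufficient condition for pathwise uniqueness. It shows that Nakao's theorem fails for every asymmetric stable process with such an index.
\end{abstract}

\tableofcontents

\section{Introduction}

Away from the origin, a self-similar Markov process is a time-changed exponential of a L\'evy process or of a Markov additive process \cite{Lamperti,CPR}. The delicate question is whether it can leave the origin. Dereich, D\"oring and Kyprianou \cite{DDK} answered it for transient real-valued processes, and \cite{KRSY} gives sufficient conditions in higher dimensions. The main text of \cite{DDK} ends by asking what this theory says about weak uniqueness for the jump equations of \cite{Doring}, which represent such processes.

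The present article applies the entrance problem to pathwise uniqueness. Two solutions of a stochastic differential equation, with the same noise and the same initial value, differ precisely when their difference leaves the origin. If the noise is stable and the coefficient is H\"older continuous, then the difference is approximately self-similar. We develop this observation far enough to determine the critical H\"older exponent for all stable processes in all dimensions.

\subsection{Equations Driven by Stable Processes}
Throughout, $Z$ is a strictly stable L\'evy process in $\R^d$ with index $\alpha\in(0,2]$. Thus $\E[e^{i\xi\cdot Z_t}]=e^{-t\psi(\xi)}$ and $\psi(c\xi)=c^\alpha\psi(\xi)$ for $c>0$. We assume non-degeneracy:
\[
\textbf{(ND)}\qquad \re\psi(\xi)>0\quad\text{for all }\xi\neq0 .
\]
For $d=1$ put $\rho=\P(Z_1>0)$. After a linear change of time, which affects none of our statements,
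\begin{equation}\label{psi}
\psi(\xi)=|\xi|^\alpha e^{i\theta\sgn\xi},\qquad \theta=\pi\alpha\big(\tfrac12-\rho\big),\qquad |\theta|<\tfrac\pi2 .
\end{equation}
If $\alpha>1$, then $|\theta|\le\pi(1-\frac\alpha2)$. For $\alpha\in(1,2)$, the inequality $\rho<\frac12$ means that positive jumps are more frequent than negative ones.

For a real-valued function $\sigma$ on $\R^d$ we consider
\begin{equation}\label{sde}
X_t=x+\int_0^t\sigma(X_{s-})\,dZ_s .
\end{equation}
A \emph{solution} is an adapted c\`adl\`ag process satisfying \eqref{sde} on a filtered space on which $Z$ is a L\'evy process. It is \emph{strong} if it is adapted to the completed filtration of $Z$. \emph{Pathwise uniqueness} holds at $x$ if any two solutions from $x$, with the same filtration and the same $Z$, coincide almost surely.

A locally Lipschitz coefficient gives pathwise uniqueness. On the line, more is known.
\begin{itemize}
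\item For Brownian motion, H\"older exponent $\frac12$ suffices by Yamada and Watanabe \cite{YW}. Barlow \cite{Barlow} showed that no smaller exponent does, even if $\sigma$ is bounded away from zero. For such $\sigma$, bounded variation also suffices (Nakao \cite{Nakao}, Le Gall \cite{LeGall}).
\item For symmetric stable processes the critical exponent is $\min\{1,1/\alpha\}$, by Komatsu \cite{Komatsu}, Bass \cite{Bass} and Bass, Burdzy and Chen \cite{BBC}. Belfadli and Ouknine \cite{BO} proved an analogue of Nakao's theorem.
\item For asymmetric processes with $\alpha\in(1,2)$, Li and Mytnik \cite{LM} and Fournier \cite{Fournier} proved uniqueness under a monotonicity condition on $\sigma$. Fournier's H\"older exponent can be written as $\frac1\alpha-|2\rho-1|$.
\end{itemize}
In dimension $d\geq2$ there are Brownian counterexamples with nearly Lipschitz coefficients \cite{WY,Swart}, but these coefficients are degenerate. To our knowledge the following two questions have remained open.

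\smallskip
(i) What is the critical exponent for asymmetric noise when $\sigma$ need not be monotone?

\smallskip
(ii) For uniformly elliptic equations in dimension $d\ge2$, does any exponent below $1$ suffice? For Brownian motion, Barlow's example only excludes exponents below $\frac12$.

\subsection{The Critical Exponent -- Main Results}
Define
\[
\gamma_*=\begin{cases}\min\big\{1,\ \frac1\alpha+|2\rho-1|\big\}&: d=1,\\[2pt] 1&: d\geq2 .\end{cases}
\]

\begin{theorem}\label{main}
Let $Z$ be strictly stable and satisfy \textbf{(ND)}.
\begin{enumerate}
\item If $\sigma$ is locally H\"older continuous with exponent $\gamma_*$, then pathwise uniqueness holds for \eqref{sde} at every $x$.
\item For every $\gamma\in(0,\gamma_*)$ there is a periodic function $\sigma:\R^d\to[1,2]$, H\"older continuous with exponent $\gamma$, with the following property. For every $x$, equation \eqref{sde} has a solution and its law is unique, but pathwise uniqueness fails and there is no strong solution.
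\end{enumerate}
\end{theorem}

For example, if $\alpha\in(1,2)$ and $Z$ is real-valued with jumps of only one sign, then $\gamma_*=\min\{1,\frac3\alpha-1\}$. For $\alpha\le\frac32$ no H\"older condition weaker than the Lipschitz condition suffices. For $d\ge2$ and $\alpha=2$, the theorem gives uniformly elliptic Brownian equations with no strong solution and with any H\"older exponent below $1$.

Our second result is a criterion for individual coefficients. Call $\sigma:\R\to\R$ \emph{piecewise Lipschitz} if, outside a finite set, it is the sum of a Lipschitz function and a step function with finitely many jumps.

\begin{theorem}\label{jump}
Let $d=1$ and $\alpha\in(1,2)$. Let $\sigma$ be piecewise Lipschitz with values in a compact subinterval of $(0,\infty)$. Then pathwise uniqueness holds at every $x$ if and only if
\[
\textbf{(M)}\qquad \big(\tfrac12-\rho\big)\big(\sigma(a+)-\sigma(a-)\big)\geq0\quad\text{for all }a\in\R .
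\]
If the inequality fails at $a$, then there is no strong solution started from $a$.
\end{theorem}

Take $\sigma=\sigma_+$ on $[0,\infty)$ and $\sigma=\sigma_-$ on $(-\infty,0)$, with constants $\sigma_\pm>0$. The solution from $x=0$ is then a real self-similar Markov process started from the origin, and its law is unique. By Theorem \ref{jump}, it is a function of its driving noise if and only if $(\frac12-\rho)(\sigma_+-\sigma_-)\ge0$. The new part of Theorem \ref{jump} is the necessity of \textbf{(M)}. Sufficiency follows the methods of \cite{LeGall,BO,Fournier}.

\subsection{Sketch of the Proof}
This subsection is heuristic and is not used later. Let $d=1$, $\alpha\in(1,2)$ and $\rho\le\frac12$. The difference $D=Y-X$ of two solutions satisfies $dD=\delta\,dZ$, where $\delta=\sigma(Y_-)-\sigma(X_-)$. For a $\gamma$-H\"older coefficient the extreme cases are
\begin{equation}\label{model}
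dD=\pm\sgn(D_-)\,|D_-|^\gamma\,dZ .
\end{equation}
These equations define real self-similar Markov processes of index $\alpha(1-\gamma)$. The L\'evy process in the Lamperti representation of $|D|$ has the Laplace exponent $k_\pm$ of Lemma \ref{powers}. With the minus sign, its Cram\'er root is
\begin{equation}\label{beta}
\beta=2\alpha\rho-1 .
\end{equation}
If $\beta>0$, then $|D|$ hits zero. By Rivero \cite{Rivero} and Fitzsimmons \cite{Fitz}, it can leave zero continuously if and only if $\beta<\alpha(1-\gamma)$. If $\beta\le0$, then zero is not hit, and by \cite{DDK} the process can be started there for every $\gamma<1$. In both cases the condition is $\gamma<\gamma_*$. The plus sign leads to Fournier's exponent instead.

The difficulty is that $\delta$ is not a function of $D$. No coefficient decreases by $h^\gamma$ over every interval of length $h$.

\textbf{Step 1:} While $D$ stays near a small value $h$, the process $X$ travels much further than $h$. Hence $D$ only feels the $\alpha$-th moments, averaged in space, of the upward and downward increments of $\sigma$.

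\textbf{Step 2:} Upward and downward increments have equal first moments. However, if $\alpha\gamma>1$, then rare steep descents dominate the $\alpha$-th moments. A sum of sawtooth functions therefore imitates the minus sign in \eqref{model}.

\textbf{Step 3:} Whenever $|D|$ falls below $\eps$, we move $Y$ by an amount of order $\eps$. A single submartingale inequality shows that these displacements vanish as $\eps\to0$, while $D$ does not.

The plan of using a lacunary coefficient and passing to the limit in a perturbed pair of solutions is due to Barlow \cite{Barlow} and was also followed in \cite{BBC}. Powers with a skewness-dependent exponent were used as test functions by Fournier \cite{Fournier}. For stochastic flows, the classification by the behaviour of the two-point motion at the diagonal is due to Le Jan and Raimond \cite{LJR}.

\subsection{Organisation of the Article}
Subsections \ref{S1}--\ref{S5} prove Theorem \ref{main}, and Subsection \ref{S6} proves Theorem \ref{jump}. The Appendix collects the facts about stable integrals and the computations with powers that these proofs use.

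\section{Proof}

We write $\cA$ for the generator of $Z$ and $\cA_\delta$ for that of $\delta Z$, where $\delta\in\R$. By scaling, for an even function $V$,
\begin{equation}\label{gen}
\cA_\delta V(h)=(\delta^+)^\alpha\,\cA V(h)+(\delta^-)^\alpha\,\cA V(-h).
\end{equation}
The letter $C$ denotes constants that may change from line to line. If $X$ solves \eqref{sde}, then $-X$ solves the equation with coefficient $\sigma(-\,\cdot)$ and noise $-Z$. When $d=1$ we therefore assume that $\rho\le\frac12$, that is $\theta\ge0$, and we define $\beta$ by \eqref{beta}. Then
\begin{equation}\label{rel}
\alpha(1-\gamma_*)=\beta^+,\qquad \tfrac\pi2(\alpha-\beta)=\tfrac\pi2+\theta .
\end{equation}

\subsection{Convergence Lemma}\label{S1}

\begin{lemma}\label{conv}
Let $\sigma$ take values in a compact interval $I\subset(0,\infty)$. Suppose that $\sigma$ is continuous, or that $d=1$, $\alpha>1$ and $\sigma$ has finitely many discontinuities. Let $\sigma_n:\R^d\to I$ converge to $\sigma$ uniformly outside every neighbourhood of the discontinuities. Suppose that
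\[
X^n=x+\int_0^\cdot\sigma_n(X^n_{s-})\,dZ_s,\qquad Y^n=x+\int_0^\cdot\sigma_n(Y^n_{s-})\,dZ_s+K^n,
\]
where $K^n$ is adapted and c\`adl\`ag, and $\sup_t|K^n_t|\to0$ in probability.

Then $(X^n,Y^n,Z)$ is tight in the Skorokhod space, and every limit point consists of two solutions of \eqref{sde} and their common noise. In particular, if pathwise uniqueness holds at $x$, then $Y^n-X^n\to0$ locally uniformly in probability.
\end{lemma}

\begin{proof}
By \eqref{max} and Aldous's criterion, $(X^n,Y^n-K^n,Z)$ is tight. Hence so is $(X^n,Y^n,Z)$. Let $(X,Y,Z)$ be a limit in law along a subsequence. The independence of the increments of $Z$ from the past of the triple is preserved in the limit. So $Z$ is a L\'evy process in the filtration of $(X,Y,Z)$.

Let $\tilde\sigma$ be bounded and continuous. By the theorem of Kurtz and Protter \cite[Theorem 2.2]{KP}, the integrals $\int\tilde\sigma(Y^n_-)\,dZ$ converge to $\int\tilde\sigma(Y_-)\,dZ$, jointly with the triple. If $\sigma$ is continuous, we take $\tilde\sigma=\sigma$. The remainder $\int(\sigma_n-\sigma)(Y^n_-)\,dZ$ vanishes by \eqref{max}.

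Otherwise, let $U$ be the union of the open intervals of length $\eta$ centred at the discontinuities. Choose $\tilde\sigma$ with values in $I$ and equal to $\sigma$ outside $U$. Applying \eqref{occ} to $Y^n-K^n$ gives
\[
\limsup_n\E\int_0^t\1_U(Y^n_s)\,ds\le C_t\,\eta .
\]
Since $U$ is open, the same bound holds for $Y$. Now replace $\tilde\sigma$ by $\sigma_n$ before the limit and by $\sigma$ after the limit. By \eqref{max}, the resulting errors vanish in probability as $n\to\infty$ and then $\eta\to0$. Thus $Y$ solves \eqref{sde}, and the same argument applies to $X$.
\end{proof}

With Lipschitz functions $\sigma_n$ and $K^n=0$, the lemma gives existence of solutions for the coefficients in Theorems \ref{main}(2) and \ref{jump}.

\subsection{Uniqueness at the Critical Exponent}\label{S2}

\begin{proposition}\label{unique}
Statement (1) of Theorem \ref{main} holds.
\end{proposition}

\begin{proof}
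The case $\gamma_*=1$ is classical, and the case $d=1$, $\alpha=2$ is \cite{YW}. In the remaining case $d=1$, $\alpha\in(1,2)$, $\beta\in(0,1)$ and $\alpha\gamma_*=\alpha-\beta$.

Let $f_\eta(x)=\re(\eta-ix)^\beta$. By Lemma \ref{powers},
\[
\cA f_\eta(x)=c_\beta\,|\eta-ix|^{\beta-\alpha}\cos\big(\theta+(\alpha-\beta)\arctan(x/\eta)\big).
\]
By \eqref{rel}, the argument of the cosine tends to $-\frac\pi2$ as $x\to-\infty$ and to $\frac\pi2+2\theta$ as $x\to+\infty$. The cosine is non-positive at both limits, and the argument is within $C\eta/|x|$ of the relevant one. Hence
\[
\cA f_\eta(x)\le C|x|^{\beta-\alpha}\min\{1,\eta/|x|\},\qquad x\ne0 .
\]

Let $X,Y$ be two solutions and $D=Y-X$. Let $T$ be the first time that $|X|\vee|Y|>R$. Before $T$ we have $|\sigma(Y)-\sigma(X)|^\alpha\le C|D|^{\alpha-\beta}$. So \eqref{gen} and Dynkin's formula \eqref{dynkin} yield
\[
\E[f_\eta(D_{t\wedge T})]\le\eta^\beta+C\,\E\int_0^t\1_{\{D_s\ne0\}}\min\{1,\eta/|D_s|\}\,ds .
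\]
As $\eta\to0$, the right-hand side vanishes and $f_\eta\to\cos(\pi\beta/2)|\cdot|^\beta$ uniformly. Thus $D_{t\wedge T}=0$ almost surely. Since $t$ and $R$ are arbitrary, $D=0$.
\end{proof}

\subsection{Starting the Difference from the Origin}\label{S3}
Fix $\gamma\in(0,1)$, an integer $b\ge2$ and a $\mathbb Z^d$-periodic Lipschitz function $\phi:\R^d\to\R$. Put
\begin{equation}\label{W}
W(x)=\sum_{k\ge0}b^{-k\gamma}\phi(b^kx).
\end{equation}
The $k$-th term has increments at most $Cb^{-k\gamma}\min\{1,b^k|h|\}$ over a displacement $h$. Hence $W$ and all its subseries are $\gamma$-H\"older with a common constant. The following condition says that a power of the difference is a submartingale on average.

\begin{itemize}
\item[\textbf{(S)}] There are $p\in(0,\alpha(1-\gamma)]$, $c>0$ and an even function $V$, homogeneous of degree $p$ and positive and smooth on $\R^d\setminus\{0\}$, such that for all small $h\neq0$
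\[
\int_{[0,1]^d}\cA_{W(x+h)-W(x)}V(h)\,dx\ \ge\ c\,|h|^{q},\qquad q:=p-\alpha(1-\gamma)\le0 .
\]
\end{itemize}
Multiplying $\phi$ by a positive constant preserves \textbf{(S)}, so we may assume that $|W|\le\frac12$.

\begin{proposition}\label{start}
If \textbf{(S)} holds and $\sigma=\frac32+W$, then pathwise uniqueness fails at every starting point.
\end{proposition}

For $\eps>0$ choose a Lipschitz function $\sigma_\eps:\R^d\to[1,2]$ with $|\sigma_\eps-\sigma|\le\eps$. We first carry out Step 1.

\begin{lemma}\label{block}
Assume \textbf{(S)}. There is $r\in(0,1)$ with the following property. Let $0<\eps\le|h|\le r$ and $x\in\R^d$. Let $X$ and $Y$ solve \eqref{sde} with coefficient $\sigma_\eps$, starting from $x$ and $x+h$, and put $D=Y-X$. Then there is a stopping time $\tau\le1$ such that $|D|\le2r$ on $[0,\tau)$, $\P(\tau\ge\eps^\alpha)\ge\frac12$ and
\begin{equation}\label{gain}
\E[V(D_\tau)]\ge V(h)+\tfrac c4\,\E[\tau].
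\end{equation}
\end{lemma}

\begin{proof}
We choose constants $m$, $\kappa$, $A$ and $r$, in this order. None of them will depend on $x$, $h$ or $\eps$.

\smallskip
\emph{A periodic approximation.} Let $b^{-n-1}<|h|\le b^{-n}$, let $m\geq1$ be an integer, and take $r$ so small that $n\ge m$. Put $\ell=b^{m-n}$, so that $|h|\le\ell\le b^{m+1}|h|$. Let $\tilde W$ be the sum of the terms in \eqref{W} with $k\ge n-m$, and set
\[
F(y)=|h|^{-q}\,\cA_{\tilde W(y+h)-\tilde W(y)}V(h).
\]
The function $F$ is $\ell\mathbb Z^d$-periodic. The omitted terms change the increment by at most
\[
Cb^{(n-m)(1-\gamma)}|h|\le Cb^{-m(1-\gamma)}|h|^\gamma .
\]
Hence, if $\kappa\le\frac12$ and $|h'-h|\le\kappa|h|$, then for all $y$
\[
\big|\sigma_\eps(y+h')-\sigma_\eps(y)-\tilde W(y+h)+\tilde W(y)\big|\le C\big(b^{-m(1-\gamma)}+\kappa^\gamma+r^{1-\gamma}\big)|h|^\gamma .
\]
The same bound holds with $\sigma$ in place of $\sigma_\eps$.

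By \eqref{gen}, the map $(u,e)\mapsto\cA_uV(e)$ is continuous on $\R\times(\R^d\setminus\{0\})$. Moreover
\[
\cA_{|h|^\gamma u}V(|h|e)=|h|^q\cA_uV(e).
\]
Therefore $|F|\le C$. By uniform continuity we can fix $m$ large and $\kappa$ small so that, for all small $r$,
\begin{equation}\label{F1}
|h|^{-q}\cA_{\sigma_\eps(y+h')-\sigma_\eps(y)}V(h')\ge F(y)-\tfrac c8\qquad\text{whenever }|h'-h|\le\kappa|h|,
\end{equation}
and so that, by \textbf{(S)}, the mean of $F$ over a period is at least $\frac{7c}8$. With $m$ fixed, the functions $y\mapsto F(\ell y)$ are equicontinuous.

\smallskip
\emph{Equidistribution.} Let $v\in[1,2]$. The law of $vZ_s$ modulo $\mathbb Z^d$ has a density that differs from $1$ by at most $\sum_{k\ne0}e^{-s\re\psi(2\pi k)}$. By \textbf{(ND)} this sum tends to zero as $s\to\infty$. By scaling, we can thus fix $A\ge1$ such that, with $\Theta=A\ell^\alpha$,
\[
\E\int_0^\Theta F(x+\sigma_\eps(x)Z_t)\,dt\ge\tfrac{6c}8\,\Theta .
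\]

Now let $r\to0$, so that $\Theta\to0$. All limits that follow are uniform in $x$, $h$ and $\eps$. By \eqref{max}, $\sup_{t\le\Theta}|X_t-x|\to0$ in probability. The same is then true of $\sup_{t\le\Theta}|\sigma_\eps(X_t)-\sigma_\eps(x)|$. A second application of \eqref{max} gives
\[
\ell^{-1}\sup_{t\le\Theta}|X_t-x-\sigma_\eps(x)Z_t|\to0\qquad\text{in probability}.
\]
By equicontinuity, for small $r$,
\begin{equation}\label{F2}
\E\int_0^\Theta F(X_t)\,dt\ge\tfrac{5c}8\,\Theta .
\end{equation}

\smallskip
\emph{The difference hardly moves.} Put $\tau=\Theta\wedge\inf\{t:|D_t-h|>\kappa|h|\}$. Before $\tau$ the integrand of $D$ is at most $C|h|^\gamma$ in modulus, and $\Theta^{1/\alpha}|h|^\gamma=o(|h|)$. So \eqref{max} shows that $\P(\tau<\Theta)\to0$ as $r\to0$. Dynkin's formula, \eqref{F1} and \eqref{F2} now give, for small $r$,
\begin{align*}
\E[V(D_\tau)]-V(h)&\ge|h|^q\,\E\int_0^\tau\big(F(X_t)-\tfrac c8\big)\,dt\\
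&\ge|h|^q\,\Theta\big(\tfrac c2-C\,\P(\tau<\Theta)\big)\ \ge\ \tfrac c4\,\Theta .
\end{align*}
In the last step we used $|h|^q\ge1$. Since $\eps^\alpha\le\Theta\le1$ for small $r$, all the claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{start}]
Fix a unit vector $e$. Since $V(h)$ is comparable to $|h|^p$, there is $\Lambda>2$ such that
\begin{equation}\label{kick}
V(h\pm\Lambda\eps e)\ge V(h)+\eps^p\qquad\text{whenever }|h|\le\eps .
\end{equation}
A \emph{kick} consists of adding $\pm\Lambda\eps e$ to $Y$, with a fair sign independent of everything else. Let $(\Lambda+1)\eps<r$.

Start $X$ and $Y$ from the same point and let both follow \eqref{sde} with coefficient $\sigma_\eps$. Put $T_0=0$. At time $T_k$ proceed as follows.
\begin{itemize}
\item If $|D|\le\eps$, apply a kick. Afterwards $\eps<|D|\le r$.
\item If $|D|>r$ or $T_k\ge1$, put $T=T_k$ and apply no further kicks.
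\item Otherwise obtain $T_{k+1}$ by adding to $T_k$ the time $\tau$ of Lemma \ref{block} for the current positions.
\end{itemize}
Each step lasts at least $\eps^\alpha$ with conditional probability at least $\frac12$. So the procedure terminates, and $T\le2$. Furthermore
\begin{equation}\label{dom}
\sup_{t\le T}|D_t|\le2r+\sup_{t\le2}|Z_t-Z_{t-}| .
\end{equation}
The right-hand side has a finite $p$-th moment because $p<\alpha$.

Let $N$ be the number of kicks. Sum \eqref{gain} and \eqref{kick} over the first $k$ steps and let $k\to\infty$, using \eqref{dom}. This gives
\begin{equation}\label{key}
\E[V(D_T)]\ge\tfrac c4\,\E[T]+\eps^p\,\E[N].
\end{equation}
The left-hand side is bounded uniformly in $\eps$, so $\E[N]\le C\eps^{-p}$. The partial sums of the kicks form a martingale. By Doob's inequality, the total displacement $K_t$ up to time $t$ satisfies
\[
\E\big[\sup_t|K_t|^2\big]\le4\Lambda^2\eps^2\,\E[N]\le C\eps^{2-p}\longrightarrow0 .
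\]

Suppose that pathwise uniqueness holds at the starting point. By Lemma \ref{conv}, $\sup_{t\le2}|D_t|\to0$ in probability as $\eps\to0$. Then $\E[V(D_T)]\to0$ by \eqref{dom}, while $\P(T\ge1)\to1$. This contradicts \eqref{key}.
\end{proof}

\subsection{Verification of Condition (S)}\label{S4}
In this subsection $\delta(x)=W(x+h)-W(x)$. The first coefficient has symmetrically distributed increments.

\begin{lemma}\label{sym}
Let $\phi(x)=\sum_{j=1}^d\cos(2\pi x_j)$ and $b=3$. Then \textbf{(S)} holds if $d\ge2$ and $\gamma<1$, and also if $d=1$ and $\gamma<\min\{1,1/\alpha\}$.
\end{lemma}

\begin{proof}
Translation by $(\frac12,\dots,\frac12)$ changes the sign of $W$, and hence of $\delta$. By \eqref{gen}, the integral in \textbf{(S)} equals
\[
\tfrac12\big(\cA V(h)+\cA V(-h)\big)\int_{[0,1]^d}|\delta|^\alpha\,dx .
\]
By Parseval's identity,
\[
\int_{[0,1]^d}\delta^2\,dx=\sum_{j=1}^d\sum_{k\geq0}3^{-2k\gamma}\big(1-\cos(2\pi3^kh_j)\big)\ge C^{-1}|h|^{2\gamma}.
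\]
For the lower bound, keep the term with $|h_j|$ maximal and $3^k|h_j|\in(\frac16,\frac12]$. Since $|\delta|\le C|h|^\gamma$ and $\alpha\le2$, it follows that $\int|\delta|^\alpha\,dx\ge C^{-1}|h|^{\alpha\gamma}$.

It remains to find $V$ with $\cA V(h)+\cA V(-h)>0$ for $h\neq0$. By continuity and homogeneity, this expression is then at least $C^{-1}|h|^{p-\alpha}$.

For $d\ge2$, take $0<p<\min\{1,\alpha(1-\gamma)\}$ and apply Lemma \ref{subharm}.

For $d=1$, take $V=|\cdot|^p$ with $(\alpha-1)^+<p\le\alpha(1-\gamma)$, and with $p<1$ if $\alpha<2$. If $\alpha=2$, then $V''>0$ away from zero. If $\alpha<2$, then by Lemma \ref{powers} the sum $k_+(p)+k_-(p)$ is a positive multiple of $\cos\theta\cos(\frac\pi2(\alpha-p))$. This is positive because $0<\alpha-p<1$.
\end{proof}

The second coefficient carries out Step 2.

\begin{lemma}\label{saw}
Let $d=1$, $\alpha\in(1,2)$, $\rho<\frac12$ and $1/\alpha<\gamma<\gamma_*$. Let $b=2$ and let $\phi$ be the $1$-periodic function with $\phi(x)=x-\min\{x/w,1\}$ on $[0,1]$. Then \textbf{(S)} holds for all sufficiently small $w>0$.
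\end{lemma}

\begin{proof}
By \eqref{rel} we can choose $p\in(\beta^+,\alpha(1-\gamma))$. Then $p<\alpha-1<1$, and $k_-(p)>0$ by Lemma \ref{powers}. Take $V=|\cdot|^p$.

Exchanging the points $x$ and $x+h$ shows that the integral in \textbf{(S)} is even in $h$. So let $0<h<4w\le\frac12$. The integral equals
\begin{equation}\label{two}
h^{p-\alpha}\Big(k_+(p)\int_0^1(\delta^+)^\alpha\,dx+k_-(p)\int_0^1(\delta^-)^\alpha\,dx\Big).
\end{equation}

For $t>0$ we have $\phi(y+t)-\phi(y)\le\min\{t,1\}$. Therefore
\begin{equation}\label{up}
\delta(x)\le\sum_{k\ge0}2^{-k\gamma}\min\{2^kh,1\}\le C_\gamma h^\gamma,
\end{equation}
where $C_\gamma$ does not depend on $w$.

Choose $n\geq0$ with $2w\le2^nh<4w$. Consider the set of $x\in[0,1]$ for which $[2^nx,2^n(x+h)]$ contains an interval $[j,j+w]$ with $j\in\mathbb Z$. It has measure at least $w$. On this set the $n$-th term of $\delta$ is at most
\[
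2^{-n\gamma}(4w-1)\le-\tfrac12\Big(\frac h{4w}\Big)^\gamma .
\]
The other terms are bounded above as in \eqref{up}. So $\delta\le-\frac14(h/4w)^\gamma$ on this set when $w$ is small. Hence \eqref{two} is at least
\[
h^{q}\Big(k_-(p)\,4^{-\alpha-\alpha\gamma}\,w^{1-\alpha\gamma}-|k_+(p)|\,C_\gamma^\alpha\Big).
\]
As $\alpha\gamma>1$, the bracket is positive for small $w$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{S5}
Statement (1) is Proposition \ref{unique}. A bounded H\"older function is also H\"older with every smaller exponent, so for (2) we may take $\gamma$ close to $\gamma_*$.

If $d\ge2$, or $\alpha\le1$, or $\rho=\frac12$, then Lemma \ref{sym} gives \textbf{(S)} for every $\gamma<\gamma_*$. In the remaining case $\gamma_*>1/\alpha$, and Lemma \ref{saw} applies. By Proposition \ref{start}, pathwise uniqueness fails at every $x$. Solutions exist by Lemma \ref{conv}. By Lemma \ref{law} their law is unique and none of them is strong.\qed

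\subsection{Proof of Theorem \ref{jump}}\label{S6}
Let $L>0$ be a Lipschitz constant for the continuous part of $\sigma$, and put $\varphi_\eta(x)=\eta/(\eta^2+x^2)$. Both directions use Le Gall's device \cite{LeGall} of interpolating between the two solutions. If $D=Y-X\ne0$, then
\begin{equation}\label{inter}
\int_0^1\varphi_\eta(X+uD-a)\,du\le\frac\pi{|D|}.
\end{equation}
As $\eta\to0$, the left-hand side tends to $\pi/|D|$ if $a$ lies strictly between $X$ and $Y$. It tends to $0$ if $a$ lies outside the closed interval with these endpoints.

\medskip
\textbf{Sufficiency.} Assume \textbf{(M)} and let $X,Y$ be two solutions. By \eqref{occ} they spend no time at the discontinuities of $\sigma$. Put $\delta=\sigma(Y)-\sigma(X)$ and $f_\eta(x)=\re(\eta-ix)^{\alpha-1}$. By Lemma \ref{powers},
\[
\cA f_\eta(x)=c_{\alpha-1}\,\frac{\eta\cos\theta-x\sin\theta}{\eta^2+x^2}.
\]
In $\cA_\delta f_\eta(D)$ this is evaluated at $x=\sgn(\delta)D$. The term with $\sin\theta$ is positive only if $\theta>0$ and $\delta D<0$. In that case \textbf{(M)} gives $|\delta|\le L|D|$.

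Let $B_a$ be the event that $a$ lies strictly between $X$ and $Y$. Then $|\delta|^\alpha\le C|D|^\alpha+C\sum_a\1_{B_a}$, where the sum runs over the jump points. Consequently, for almost all times,
\begin{equation}\label{suff}
\cA_\delta f_\eta(D)\le C|D|^{\alpha-1}+C\sum_a\1_{B_a}\,\varphi_\eta(D).
\end{equation}

For $u\in[0,1]$, the process $X+uD$ is a stable integral whose integrand is bounded and bounded away from zero. So \eqref{occ}, the limit in \eqref{inter} and Fatou's lemma give
\[
\E\int_0^t\1_{B_a}|D_s|^{-1}\,ds<\infty .
\]
Since $\varphi_\eta(D)\le|D|^{-1}$, the last term of \eqref{suff} disappears as $\eta\to0$, by dominated convergence. Let $T$ be the first time that $|D|>R$. Dynkin's formula shows that the locally bounded function $m(t)=\E[|D_{t\wedge T}|^{\alpha-1}]$ satisfies $m(t)\le C\int_0^tm(s)\,ds$. Hence $m=0$, and $D=0$ because $R$ is arbitrary.

\medskip
\textbf{Necessity.} After a translation we may assume that $\rho<\frac12$ and $\sigma(0-)-\sigma(0+)=2j>0$. We suppose that pathwise uniqueness holds at $0$ and derive a contradiction. Lemma \ref{law} then also excludes strong solutions. Choose $R\in(0,1)$ such that $\sigma$ has no other discontinuity in $[-3R,3R]$.

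\smallskip
\emph{A function that measures local time.} Put $g_\eta(x)=\re[e^{-i\theta}(\eta-ix)^{\alpha-1}]$. By Lemma \ref{powers}, $\cA g_\eta=c_{\alpha-1}\varphi_\eta$. The functions $g_\eta$ are $(\alpha-1)$-H\"older with a common constant, and they converge uniformly to
\[
g(x)=|x|^{\alpha-1}\cos\big(\theta+\tfrac\pi2(\alpha-1)\sgn x\big).
\]
Since $0\le\theta\le\pi(1-\frac\alpha2)$, we have $g\ge0$, and $g>0$ on $(-\infty,0)$.

Let $X^0$ be a solution started from $0$. It is a time change of a copy of $Z$. So with positive probability it spends positive time in $(-\infty,0)$ before leaving $(-R,R)$. We can therefore fix $t_0\in(0,1]$ with
\[
c_0:=\E\big[g(X^0_{t_0});\ \sup_{t\le t_0}|X^0_t|<R\big]>0 .
\]

\smallskip
\emph{The perturbed pair.} Let $0<4\eps<r\le\min\{R,j/(2L)\}$. Let $\sigma_\eps(x)$ be the average of $\sigma$ over $[x-\frac\eps2,x+\frac\eps2]$. This function is Lipschitz. For $x<y$ in $[-2R,2R]$ with $y-x\ge\eps$,
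\begin{equation}\label{ramp}
\sigma_\eps(y)-\sigma_\eps(x)\le L(y-x)-j\,\1_{\{x\le0\le y\}} .
\end{equation}

Start $X$ and $Y$ from $0$ and let both follow \eqref{sde} with coefficient $\sigma_\eps$. Up to the time
\[
T=t_0\wedge\inf\{t:|X_t|\ge R\text{ or }|D_t|\ge r\},
\]
add $\pm3\eps$ to $Y$, with an independent fair sign, whenever $|D|\le\eps$. After such a kick $2\eps\le|D|\le4\eps$. The kicks cannot accumulate, by \eqref{max}. Let $N$ be their number, and put
\[
J=\E\int_0^T\1_{\{X_tY_t\le0\}}\,|D_t|^{-1}\,dt .
\]
From now on, constants do not depend on $r$ or $\eps$.

\smallskip
\emph{An upper bound for $J$.} Fix $p\in(\beta^+,\alpha-1)$. This is possible because $\rho<\frac12$, and it gives $k_-(p)>0$. Let $V=|\cdot|^p$, $\delta=\sigma_\eps(Y)-\sigma_\eps(X)$ and $t<T$.

If $XY\le0$, then \eqref{ramp} gives $\delta\sgn D\le-j/2$. Since $p<\alpha-1$ and $|D|\le r$, we obtain
\[
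\cA_\delta V(D)\ge C^{-1}|D|^{p-\alpha}\ge C^{-1}r^{p+1-\alpha}|D|^{-1}.
\]
If $XY>0$, then either $\delta D\le0$ or $|\delta|\le L|D|$. In both cases $\cA_\delta V(D)\ge-C$.

Each kick increases $V(D)$ by at least $(2^p-1)\eps^p$. Also $\sup_{t\le T}|D_t|\le1+C\sup_{t\le1}|Z_t-Z_{t-}|$. Applying Dynkin's formula between the kicks, we obtain
\begin{equation}\label{upper}
\eps^p\,\E[N]+r^{p+1-\alpha}J\le C .
\end{equation}
As before, Doob's inequality shows that the total displacement caused by the kicks vanishes as $\eps\to0$.

\smallskip
\emph{A lower bound for $J$.} Apply Dynkin's formula between the kicks to $g_\eta(X+uD)$, and integrate over $u\in[0,1]$. Each kick changes $g_\eta(X+uD)$ by at most $C\eps^{\alpha-1}$. Let $\eta\to0$, using \eqref{inter} and the bound $|D|\ge\eps$ for dominated convergence. Together with \eqref{upper} this gives
\begin{equation}\label{lower}
\E\int_0^1g(X_T+uD_T)\,du\le C\eps^{\alpha-1}\E[N]+CJ\le C\eps^{\alpha-1-p}+Cr^{\alpha-1-p}.
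\end{equation}

Now let $\eps\to0$ with $r$ fixed. By Lemmas \ref{conv} and \ref{law} and pathwise uniqueness, $(X,D)$ converges in law to $(X^0,0)$. On the event $\{\sup_{t\le t_0}|X_t|<R,\ \sup_{t\le t_0}|D_t|<r\}$ we have $T=t_0$. Moreover, $X^0$ is almost surely continuous at $t_0$. Since $g\ge0$, the left-hand side of \eqref{lower} has lower limit at least $c_0$. Thus $c_0\le Cr^{\alpha-1-p}$ for all small $r$, which is impossible.\qed

\subsection{Remarks on the Proof}

\begin{remark}[The two exponents]
A H\"older coefficient and a step coefficient differ in the size of $\int|\sigma(x+h)-\sigma(x)|^\alpha dx$. For the coefficients of Subsection \ref{S4} it is of order $h^{\alpha\gamma}$, and for a step it is of order $h$. A step therefore acts like $\gamma=1/\alpha$. This value is critical for symmetric noise, and it lies below $\gamma_*$ for asymmetric noise.
\end{remark}

\begin{remark}[Drift]
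Theorem \ref{main}(1) remains true if a locally Lipschitz drift is added to \eqref{sde}. In the proof of Proposition \ref{unique} the drift contributes at most $C|D|^\beta$, and Gronwall's lemma applies.
\end{remark}

\begin{remark}[What remains open]
Theorem \ref{main} identifies the critical power and shows that uniqueness holds there. It does not identify the critical logarithmic correction to the modulus of continuity. For asymmetric noise the proof of Lemma \ref{saw} needs $w\to0$ as $\gamma\uparrow\gamma_*$, so this finer question requires a further argument.
\end{remark}

\appendix

\section{Results for stable processes}

A.1. {\bf Time change.} Let $H\ge0$ be bounded and predictable, and put $A_t=\int_0^tH_s^\alpha\,ds$. On an extension of the probability space there is a process $S$, with the law of $Z$, such that
\[
M_t:=\int_0^tH_s\,dZ_s=S_{A_t}.
\]
See Rosi\'nski and Woyczy\'nski \cite{RW} and Kallenberg \cite{Kallenberg}. For scalar $H$ the proof is the same in every dimension: one stops the martingales $\exp(i\xi\cdot M_t+\psi(\xi)A_t)$ at the inverse of $A$.

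Splitting a bounded real-valued $H$ into its positive and negative parts gives, for $a,\lambda>0$,
\begin{equation}\label{max}
\P\Big(\sup_{s\le t}|M_s|>\lambda\Big)\le\P\Big(\int_0^t|H_s|^\alpha ds>a\Big)+2\,\P\Big(a^{1/\alpha}\sup_{s\le1}|Z_s|>\frac\lambda2\Big).
\end{equation}
If $d=1$ and $\alpha>1$, then the density of $Z_s$ is bounded by $Cs^{-1/\alpha}$, which is locally integrable in $s$. Hence, if $H$ takes values in a compact interval $I\subset(0,\infty)$ and $f\ge0$,
\begin{equation}\label{occ}
\E\int_0^tf(x+M_s)\,ds\le C_{t,I}\int_\R f(y)\,dy .
\end{equation}

The next lemma is standard. Its second part is the argument of Engelbert \cite{Engelbert}.

\begin{lemma}\label{law}
Let $\sigma$ be measurable with values in a compact subinterval of $(0,\infty)$. Then the law of $(X,Z)$ is the same for all solutions from $x$. If there is a strong solution from $x$, then pathwise uniqueness holds at $x$.
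\end{lemma}

\begin{proof}
We have $X_t=x+S_{A_t}$, and $A$ is the inverse of $s\mapsto\int_0^s\sigma(x+S_u)^{-\alpha}du$. This determines the law of $X$. Since $Z=\int\sigma(X_-)^{-1}dX$, it also determines the joint law. If one solution has the form $X=\Phi(Z)$, then by equality of the joint laws every solution satisfies $X=\Phi(Z)$ almost surely.
\end{proof}

A.2. {\bf Dynkin's formula.} Let $H$ be bounded, real-valued and predictable. Let $\tau$ be a bounded stopping time such that $x+M_t$ stays in a fixed compact set for $t<\tau$. Suppose that $f$ is continuous, is $C^2$ near that set, and grows at most like $|y|^p$ for some $p<\alpha$. Then It\^o's formula gives
\begin{equation}\label{dynkin}
\E[f(x+M_\tau)]=f(x)+\E\int_0^\tau\cA_{H_s}f(x+M_s)\,ds .
\end{equation}
Indeed, write $f$ as the sum of a compactly supported $C^2$ function and a function that vanishes near the compact set. The second function only involves jumps bounded away from zero and is handled by the compensation formula.

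\bigskip

A.3. {\bf Powers on the line.} Complex powers are principal values.

\begin{lemma}\label{powers}
Let $d=1$, $0<p<\min\{1,\alpha\}$ and $c_p=p\,\Gamma(\alpha-p)/\Gamma(1-p)$. For $\eta>0$,
\begin{equation}\label{complex}
\cA\,(\eta-i\,\cdot)^p(x)=c_p\,e^{i\theta}(\eta-ix)^{p-\alpha}.
\end{equation}
For $\pm x>0$ we have $\cA|\cdot|^p(x)=k_\pm(p)|x|^{p-\alpha}$, where
\[
k_\pm(p)=\frac{c_p}{\cos(\pi p/2)}\,\cos\big(\tfrac\pi2(\alpha-p)\pm\theta\big).
\]
In particular, $k_-(p)$ is a positive multiple of $\sin(\frac\pi2(p-\beta))$. It is positive if $\beta^+<p<\min\{1,\alpha\}$.
\end{lemma}

\begin{proof}
For $\re w\ge0$,
\[
w^p=\frac p{\Gamma(1-p)}\int_0^\infty(1-e^{-w\xi})\,\xi^{-1-p}\,d\xi .
\]
This shows that $w\mapsto w^p$ is $p$-H\"older on the closed right half-plane. Take $w=\eta-ix$. By \eqref{psi}, $\cA e^{i\xi\cdot}=-\xi^\alpha e^{i\theta}e^{i\xi\cdot}$ for $\xi>0$. So Fubini's theorem gives \eqref{complex}.

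As $\eta\to0$, the function $\re(\eta-ix)^p$ converges to $\cos(\pi p/2)|x|^p$. The convergence is uniform on $\R$, and holds locally with all derivatives away from zero. Taking real parts in \eqref{complex} gives the formula for $k_\pm$. Finally, $\frac\pi2(\alpha-p)-\theta=\frac\pi2-\frac\pi2(p-\beta)$, and $\beta\geq-1$.
\end{proof}

A.4. {\bf Subharmonic functions in higher dimensions.} Let $\cA^s=\frac12(\cA_1+\cA_{-1})$. This is the generator of the symmetric stable process with exponent $\re\psi$.

\begin{lemma}\label{subharm}
Let $d\ge2$ and $0<p<\min\{1,\alpha\}$. There is an even function $V$, homogeneous of degree $p$ and positive and smooth on $\R^d\setminus\{0\}$, such that $\cA^sV>0$ on $\R^d\setminus\{0\}$.
\end{lemma}

\begin{proof}
For a smooth function $a>0$ on the unit sphere put
\[
V_a(x)=\int|u\cdot x|^p\,a(u)\,du,\qquad V_a^\eta(x)=\int\frac{\re(\eta-iu\cdot x)^p}{\cos(\pi p/2)}\,a(u)\,du .
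\]
Then $V_a$ is even and homogeneous of degree $p$, and it is positive away from zero. It is smooth away from zero, because a rotation of $x$ can be transferred to $a$. Also $V_a^\eta\to V_a$ uniformly as $\eta\to0$.

Let $\Delta_\alpha=-(-\Delta)^{\alpha/2}$. The function $V_1$ is a positive multiple of $|x|^p$. The classical formula
\[
\Delta_\alpha|x|^p=2^\alpha\,\frac{\Gamma(\frac{d+p}2)\,\Gamma(\frac{\alpha-p}2)}{|\Gamma(-\frac p2)|\,\Gamma(\frac{d+p-\alpha}2)}\,|x|^{p-\alpha}
\]
shows that $\Delta_\alpha V_1>0$, since $d+p>\alpha$.

Put $v=a\re\psi-1$ on the sphere. Applying \eqref{complex} with $\theta=0$ in each direction $u$ gives
\begin{equation}\label{diff}
\cA^sV_a^\eta(x)-\Delta_\alpha V_1^\eta(x)=\frac{c_p}{\cos(\pi p/2)}\int v(u)\,\re(\eta-iu\cdot x)^{p-\alpha}\,du .
\end{equation}
Let $\|v\|$ be the supremum norm if $\alpha\le1$, and the $C^1$ norm if $\alpha>1$. We claim that \eqref{diff} is at most $C\|v\|$ in modulus for $1\le|x|\le2$ and $\eta\le1$. By scaling it is enough to consider $|x|=1$.

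If $\alpha\le1$, the claim holds because $|u\cdot x|^{p-\alpha}$ is integrable. If $\alpha>1$, put $t=u\cdot x$ and write the integral as
\[
\int_{-1}^1\bar v(t)\re(\eta-it)^{p-\alpha}\,dt .
\]
Here $\int|\bar v|\le C\|v\|$, and $\bar v$ has $C^1$ norm at most $C\|v\|$ on $[-\frac12,\frac12]$. This bounds the contribution of $|t|>\frac12$. On $[-\frac12,\frac12]$ the contribution of $\bar v(t)-\bar v(0)$ is at most $C\|v\|\int|t|^{1+p-\alpha}dt$, which is finite. Finally, $\int_{-1/2}^{1/2}(\eta-it)^{p-\alpha}dt$ is bounded uniformly in $\eta$, as one sees by moving the contour away from the origin. This proves the claim.

Let $\eta\to0$ in the sense of distributions and use continuity. We obtain $|\cA^sV_a-\Delta_\alpha V_1|\le C\|v\|$ on the unit sphere.

By \textbf{(ND)}, $\re\psi$ is positive on the sphere. It has the form $\int|\xi\cdot u|^\alpha\lambda(du)$ with a finite measure $\lambda$. So it is continuous, and it is $C^1$ if $\alpha>1$. We can therefore choose a smooth $a>0$ close to $1/\re\psi$ for which $\|v\|$ is as small as we wish. Then $\cA^sV_a>0$ on the sphere, and by homogeneity on all of $\R^d\setminus\{0\}$.
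\end{proof}

\end{document}
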